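\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Endpoint bounds for dilation groups]{Sharp endpoint bounds for singular integrals and maximal operators with Zygmund-type dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular integrals associated with the Zygmund dilations $(sx_1,tx_2,stx_3)$ satisfy
\[
|\{|Tf|>\lambda\}|\lesssim\int\frac{|f|}{\lambda}\log\Big(e+\frac{|f|}{\lambda}\Big),
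\]
which is the singular integral counterpart of C\'ordoba's maximal theorem. The same bound holds for the singular integrals and the maximal operator of every expanding two-parameter group of diagonal dilations, in every dimension. For an arbitrary $k$-parameter group of diagonal dilations of $\R^n$, both operators have $L^p$ norm $O((p-1)^{-k})$ as $p\to1$. These estimates are sharp.
\end{abstract}
\maketitle

\section{Introduction}

A $k$-parameter group of diagonal dilations of $\R^n$ has the form
\[
x\mapsto\big(e^{\ell_1(t)}x_1,\dots,e^{\ell_n(t)}x_n\big),\quad t\in\R^k,
\]
where $\ell=(\ell_1,\dots,\ell_n):\R^k\to\R^n$ is linear and injective. Two kinds of operators come with such a group. The first is the maximal operator $M_\ell$ over the dilates of a cube. The second is the class of singular integrals $T$ of Ricci and Stein \cite{RS}, whose kernels are sums of dilates of bump functions with cancellation. Both are bounded on $L^p$ for $1<p<\infty$. If we regard them as $n$-parameter operators, we get norms of order $(p-1)^{-n}$ near $p=1$ and weak type bounds on $L(\log L)^{n-1}$. The problem is whether $n$ can be replaced by the true number of parameters $k$.

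The first case beyond the one-parameter and product theories is that of the Zygmund dilations $\ell(t)=(t_1,t_2,t_1+t_2)$. Here C\'ordoba \cite{Co} proved by a covering argument that $M_\ell$ is of weak type $L\log L$, just like the strong maximal operator in the plane. Fefferman and Pipher \cite{FP} developed the weighted theory of the corresponding singular integrals, and estimated the growth of their $L^p$ norms by means of sharp weighted inequalities. See \cite{HLMV} for later work. To our knowledge, neither the analog of C\'ordoba's theorem nor the optimal growth has been obtained for these operators. The endpoint theory of product singular integrals, for which we refer to \cite{Fe} and the recent papers \cite{BP,Ch}, concerns the full group $k=n$.

For maximal operators, Soria \cite{So} and Rey \cite{Re} showed that counting parameters gives the wrong answer when the side lengths are arbitrary monotone functions of the parameters. Zygmund's conjecture is also the subject of a recent preprint of Martikainen \cite{Ma}, where the maximal function is compared with square functions that omit one coordinate. Our Lemma \ref{lem:area} is a comparison of this kind in which $n-k$ coordinates are omitted. We claim no novelty for the maximal estimates when $n\le k+1$.

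In this paper we show that, for every $\ell$,
\begin{equation}\label{intro1}
\|M_\ell\|_{L^p\to L^p}\lesssim(p')^k,\qquad \|T\|_{L^p\to L^p}\lesssim(pp')^k,\qquad 1<p<\infty.
\end{equation}
If some element of the group expands all the coordinates, and if $k\le2$ or $n\le k+1$, we also prove that
\begin{equation}\label{intro2}
|\{M_\ell f>\lambda\}|+|\{|Tf|>\lambda\}|\lesssim\int\frac{|f|}{\lambda}\log^{k-1}\Big(e+\frac{|f|}{\lambda}\Big).
\end{equation}
This covers the Zygmund dilations, all expanding two-parameter groups, and all expanding groups in dimension at most four. We do not prove \eqref{intro2} for $3\le k\le n-2$.

The strategy is taken from Shaabani's work on bi-parameter paraproducts \cite[Lemmas 3.3 and 3.4]{Sh}. In place of a stopping time, one discards the rectangles that lie in an enlarged level set, and bounds the $L^2$ norm of the remainder by Brossard's inequality \cite{Br}. The level is chosen so that the loss caused by the enlargement is recovered. The splitting itself goes back to Chang and Fefferman \cite{CF}, and the continuous form of Brossard's inequality is due to Merryfield \cite{Me}.

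For a general dilation group we do not have Brossard's inequality, since one parameter moves several coordinates. Our substitute is Lemma \ref{lem:local}, which bounds the energy of $f$ on the rectangles with small average by an $L(\log L)^{k-1}$ integral. We combine it with an identity for convex polyhedra which selects $k$ of the $n$ coordinates at a time. We treat the maximal operator first and then pass to singular integrals. The next section contains the notation and the tools common to both.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, $\one=(1,\dots,1)$ and $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. Inequalities between vectors are understood coordinatewise. For $s\in\R^n$, let
\begin{gather*}
e^sx:=(e^{s_1}x_1,\dots,e^{s_n}x_n),\qquad \varphi_s(x):=e^{-(s_1+\dots+s_n)}\varphi(e^{-s}x),\\
R(x,s):=\{y:\ |y_a-x_a|<e^{s_a}\text{ for all }a\in[n]\}.
\end{gather*}
The average of $f$ over $R$ is $\langle f\rangle_R$, and $M$ is the uncentered strong maximal operator, which is bounded on $L^p$ for $p>1$. For $A\subseteq[n]$ we put $\partial_A=\prod_{a\in A}\partial_{x_a}$. Implicit constants may depend on $\ell$, but never on $p$.

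\begin{definition}
A set $A\subseteq[n]$ is spanning if the forms $\{\ell_a\}_{a\in A}$ span the dual of $\R^k$. A spanning set with $k$ elements is a basis. We call $\ell$ expanding if there is $t^*\in\R^k$ with $\ell_a(t^*)>0$ for all $a$.
\end{definition}

The letter $B$ always denotes a basis. Thus $(\ell_a(t))_{a\in B}$ is a system of linear coordinates on $\R^k$.

\subsection{The Gaussian Extension}

Let $\gamma(x)=(2\pi)^{-1/2}e^{-x^2/2}$, and let $G^a_r$ be convolution with $e^{-r}\gamma(e^{-r}\cdot)$ in the variable $x_a$. We call $f$ \emph{admissible} if it is bounded, nonnegative, compactly supported and not zero a.e. For such $f$ we set
\[
u(\cdot,s):=G^1_{s_1}\cdots G^n_{s_n}f>0,\qquad D_a:=e^{s_a}\partial_{x_a},\qquad u_A:=\Big(\prod_{a\in A}D_a\Big)u.
\]
The heat equation reads $\partial_{s_b}u_A=D_b^2u_A$ for $b\notin A$. The point of the next lemma is that the coordinates outside $A$ cost nothing. The convex function in its proof is a standard Bellman function (cf.\ \cite{NT}), and the second part is Yano's extrapolation argument \cite{Ya}.

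\begin{lemma}\label{lem:fisher}
Let $f$ be admissible and $A\subseteq[n]$. Then
\begin{align}
&\int_{\R^A}\sup_{s_{A^c}}\Big(\int u_A^2u^{p-2}\,dx\Big)ds_A\le(p-1)^{-|A|}\int f^p,\quad 1<p\le2,\label{fisherp}\\
&\int_{\R^A}\sup_{s_{A^c}}\Big(\int \frac{u_A^2}{1+u}\,dx\Big)ds_A\lesssim\int f\log^{|A|}(e+f).\label{fisher1}
\end{align}
\end{lemma}

\begin{proof}
For $1\le p\le2$, let $\delta=2-p$ and $\Phi(y,z)=y^2z^{-\delta}$, where $z>0$. The second derivative of $\Phi$ in the direction $(\dot y,\dot z)$ is
\begin{equation}\label{hessian}
\Phi''(y,z)[\dot y,\dot z]=z^{-\delta}\big(2\dot y^2-4\delta\dot yX+\delta(1+\delta)X^2\big),\quad X=\frac{y\dot z}{z}.
\end{equation}
Minimizing in $X$ shows that this is at least $\frac{2(1-\delta)}{1+\delta}z^{-\delta}\dot y^2\ge(p-1)\Phi(\dot y,z)$. In particular, $\Phi$ is convex.

Let $F$ and $g\ge0$ be bounded integrable functions on the line, and let $\varepsilon>0$. Put $y=G_rF$, $z=\varepsilon+G_rg$ and $D=e^r\partial_x$. The heat equation and an integration by parts give
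\begin{equation}\label{ito}
\frac{d}{dr}\int\Phi(y,z)\,dx=-\int\Phi''(y,z)[Dy,Dz]\,dx.
\end{equation}
By Jensen's inequality, $0\le\int\Phi(y,z)\le\int\Phi(F,\varepsilon+g)$ for every $r$. Hence
\[
(p-1)\iint\Phi(DG_rF,\varepsilon+G_rg)\,dx\,dr\le\int\Phi(F,\varepsilon+g)\,dx.
\]
We apply this in each variable $x_a$, $a\in A$, in turn, starting from $F=g=f$. With $v=\prod_{a\in A}G^a_{s_a}f$ and $v_A=(\prod_{a\in A}D_a)v$, the result is
\[
(p-1)^{|A|}\int_{\R^A}\int\Phi(v_A,\varepsilon+v)\,dx\,ds_A\le\int f^p.
\]
The pair $(u_A,\varepsilon+u)$ is the convolution of $(v_A,\varepsilon+v)$ with a probability measure in the remaining variables. So $\int\Phi(u_A,\varepsilon+u)\,dx\le\int\Phi(v_A,\varepsilon+v)\,dx$ for every $s_{A^c}$, and \eqref{fisherp} follows as $\varepsilon\downarrow0$.

For \eqref{fisher1}, write $f=\sum_{j\ge0}f^j$, where $f^0=f1_{\{f\le1\}}$ and $f^j=f1_{\{2^{j-1}<f\le2^j\}}$ for $j\ge1$. We omit the zero terms. Let $u^j$ be the extension of $f^j$, and put $\varepsilon_j=2^{-j-1}$ and $p_j=1+\frac1{j+1}$. Since $\sum\varepsilon_j\le1$ and $\varepsilon_j^{1-p_j}=2$, the Cauchy--Schwarz inequality gives
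\[
\frac{u_A^2}{1+u}\le\sum_j\frac{(u^j_A)^2}{\varepsilon_j+u^j}\le2\sum_j(u^j_A)^2(u^j)^{p_j-2}.
\]
By \eqref{fisherp} and $(f^j)^{p_j}\le2f^j$, the left side of \eqref{fisher1} is at most $4\sum_j(j+1)^{|A|}\int f^j$, as required.
\end{proof}

\subsection{Area Functions and Enlarged Level Sets}

\begin{definition}
A test family is a measurable map $t\mapsto\chi^t$ from $\R^k$ into a bounded subset of the Schwartz class $\mathcal S(\R^n)$, which vanishes for $t$ outside a bounded set.
\end{definition}

Constants may depend on the bounded subset of $\mathcal S(\R^n)$, but not on the set of $t$ for which $\chi^t\ne0$. Fix a basis $B$ and a test family. For $j\in\Z^B$, let
\[
Q_j:=\{t\in\R^k:\ j_a\le\ell_a(t)<j_a+1\text{ for }a\in B\}.
\]
For $F\in L^2(\R^n\times\R^k)$, we define
\begin{equation}\label{defW}
g_j:=\int_{Q_j}(\partial_B\chi^t)_{\ell(t)}*F(\cdot,t)\,dt,\qquad WF:=\sup_{m\in\Z^B}\Big|\sum_{j\ge m}g_j\Big|,
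\end{equation}
and the area function
\[
SF(x):=\Big(\int_{\R^k}\big\langle|F(\cdot,t)|^2\big\rangle_{R(x,\ell(t))}\,dt\Big)^{\frac12}.
\]
Only finitely many $g_j$ are nonzero, so $WF\ge|\sum_jg_j|$. The first estimate for $W$ is a version of Cotlar's inequality.

\begin{lemma}\label{lem:cotlar}
We have $\|WF\|_2\lesssim\|\chi\|\,\|F\|_2$, where $\|\chi\|:=\sup_t\sum_{|\alpha|\le2k}\|\partial^\alpha\chi^t\|_1$ and the constant depends only on $\ell$.
\end{lemma}

\begin{proof}
Assume that $\|\chi\|=1$, and let $\rho(y)=\min(|y|,|y|^{-1})$. Then
\[
|\hat g_j(\xi)|\lesssim h_j(\xi)\prod_{a\in B}\rho(e^{j_a}\xi_a),\qquad h_j(\xi)^2:=\int_{Q_j}|\hat F(\xi,t)|^2dt.
\]
Write $1_{\{j_a\ge m_a\}}=\hat\gamma(e^{m_a}\xi_a)+r_a$. We have $|r_a|\lesssim|e^{m_a}\xi_a|^{1/2}$ if $j_a\ge m_a$, and $|r_a|\lesssim|e^{m_a}\xi_a|^{-1/2}$ otherwise. In both cases
\[
|r_a|\,\rho(e^{j_a}\xi_a)\lesssim e^{-|j_a-m_a|/2}\rho(e^{j_a}\xi_a)^{\frac12}.
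\]
Expanding the product over $a\in B$ gives
\[
\sum_{j\ge m}g_j=\sum_{A\subseteq B}\Big(\prod_{a\in B\setminus A}G^a_{m_a}\Big)H_{A,m_A},\qquad \hat H_{A,m_A}:=\sum_j\hat g_j\prod_{a\in A}r_a.
\]
Since $\sum_j\prod_{a\in B}\rho(e^{j_a}\xi_a)\lesssim1$, the Cauchy--Schwarz inequality yields
\[
|\hat H_{A,m_A}|^2\lesssim\sum_jh_j^2\prod_{a\in A}e^{-|j_a-m_a|},
\]
and therefore $\sum_{m_A}\|H_{A,m_A}\|_2^2\lesssim\|F\|_2^2$. We now bound the supremum over $m_{B\setminus A}$ by iterated one-dimensional maximal operators, and the supremum over $m_A$ by the $\ell^2$ sum.
\end{proof}

The next lemma carries out the splitting described in the introduction. From now on,
\[
\Theta(y):=\min(y^2,y^{1/2}),\quad y\ge0.
\]

\begin{lemma}\label{lem:split}
For every $\lambda>0$ we have $|\{WF>\lambda\}|\lesssim\int\Theta(SF/\lambda)$.
\end{lemma}

\begin{proof}
Suppose first that all $\chi^t$ are supported in $[-r,r]^n$, where $r\ge1$. Fix $h>0$ and put $\Omega=\{SF>h\}$. Call $(y,t)$ bad if more than half of $R(y,\ell(t))$ lies in $\Omega$. Write $F=F'+F''$, where $F''$ is the restriction of $F$ to the bad pairs. Since $x\in R(y,s)$ if and only if $y\in R(x,s)$,
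\[
\|F'\|_2^2\le2\iint|F(y,t)|^2\frac{|R(y,\ell(t))\setminus\Omega|}{|R(y,\ell(t))|}\,dy\,dt=2\int_{\Omega^c}(SF)^2.
\]
The function $WF''$ vanishes outside the union of the $2r$-fold dilates of the bad rectangles. This union lies in $\{M1_\Omega>\frac12(2r)^{-n}\}$, whose measure is $\lesssim r^{2n}|\Omega|$. By Lemma \ref{lem:cotlar},
\begin{equation}\label{splitcompact}
|\{WF>\lambda\}|\lesssim r^{2n}|\{SF>h\}|+\frac{\|\chi\|^2}{\lambda^2}\int_{\{SF\le h\}}(SF)^2.
\end{equation}

In the general case we may take $\lambda=1$. A smooth dyadic partition of unity gives $\chi^t=\sum_{\nu\ge0}\chi^{t,\nu}$, where the $\nu$th family is supported in $[-2^{\nu+1},2^{\nu+1}]^n$ and has norm $\lesssim_q2^{-q\nu}$ for every $q$. We apply \eqref{splitcompact} to this family at height $2^{-\nu-1}$, with $h=h_\nu=2^{(4n+2)\nu}$. Since $y^2\le h_\nu^{3/2}\Theta(y)$ for $y\le h_\nu$, we obtain
\[
|\{WF>1\}|\lesssim\sum_{\nu\ge0}\big(2^{2n\nu}h_\nu^{-1/2}+2^{2\nu-2q\nu}h_\nu^{3/2}\big)\int\Theta(SF).
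\]
The series converges if $q$ is large.
\end{proof}

To pass from such estimates to $L^p$ norms, we use
\begin{equation}\label{layer}
\int_0^\infty p\lambda^{p-1}\Theta(y/\lambda)\,d\lambda=\Big(\frac{p}{p-\frac12}+\frac p{2-p}\Big)y^p\lesssim y^p,\quad 1\le p\le\tfrac32.
\end{equation}

\section{Maximal Operators of Dilation Groups}

The maximal operator associated with $\ell$ is
\[
M_\ell f(x):=\sup_{t\in\R^k}\langle|f|\rangle_{R(x,\ell(t))}.
\]
Since $M_\ell\le M$, its norm on $L^p$ is $O((p')^n)$. We now replace $n$ by $k$. Put
\[
\Psi(y):=y\log^{k-1}(e+y),
\]
and consider the hypothesis
\begin{equation}\label{hyp}
\ell\text{ is expanding, and either }k\le2\text{ or }n\le k+1.\tag{H}
\end{equation}

\begin{theorem}\label{thm:max}
For every injective linear map $\ell:\R^k\to\R^n$,
\begin{equation}
\|M_\ell f\|_p\lesssim(p')^k\|f\|_p,\quad 1<p<\infty.\tag{I}
\end{equation}
If \eqref{hyp} holds, then also
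\begin{equation}
|\{M_\ell f>\lambda\}|\lesssim\int\Psi(|f|/\lambda),\quad\lambda>0.\tag{II}
\end{equation}
\end{theorem}

By the usual density argument, the case $k=2$ has the following consequence.

\begin{corollary}
Let $\alpha_a,\beta_a\ge0$ and $\alpha_a+\beta_a>0$ for $a\in[n]$. The rectangles with side lengths $s^{\alpha_1}t^{\beta_1},\dots,s^{\alpha_n}t^{\beta_n}$, where $s,t>0$, differentiate every function that is locally in $L\log L(\R^n)$.
\end{corollary}

For admissible $f$, we set
\[
Nf(x):=\sup\{u(y,\ell(t)):\ t\in\R^k,\ y\in R(x,\ell(t))\}.
\]
Then $M_\ell f\lesssim Nf\lesssim Mf$. We also set
\[
F_B(x,t):=u_B(x,\ell(t)),\qquad S_Bf:=SF_B.
\]
Using $(\ell_a(t))_{a\in B}$ as coordinates, we deduce from \eqref{fisherp} that
\begin{equation}\label{fisherB}
\iint (u_B^2u^{p-2})(x,\ell(t))\,dx\,dt\lesssim(p-1)^{-k}\int f^p,\quad1<p\le2.
\end{equation}
In particular, $F_B\in L^2$. Two lemmas are needed for Theorem \ref{thm:max}.

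\begin{lemma}\label{lem:area}
For every $\ell$, every admissible $f$ and every $\lambda>0$,
\[
|\{Nf>\lambda\}|\lesssim\sum_B\int\Theta(S_Bf/\lambda).
\]
\end{lemma}

\begin{lemma}\label{lem:local}
Assume \eqref{hyp}. For every basis $B$ and every admissible $f$,
\[
\iint_{\{u(x,\ell(t))\le1\}}u_B(x,\ell(t))^2\,dx\,dt\lesssim\int\Psi(f).
\]
\end{lemma}

We postpone their proofs and first derive the theorem.

\begin{proof}[Proof of Theorem \ref{thm:max}]
By monotone convergence, we may assume that $f$ is admissible. In (I), the range $p\ge\frac32$ follows from $M_\ell\le M$, so let $1<p\le\frac32$. By the definition of $N$,
\[
(S_Bf)^2\le(Nf)^{2-p}J_B,\qquad J_B(x):=\int_{\R^k}\big\langle(u_B^2u^{p-2})(\cdot,\ell(t))\big\rangle_{R(x,\ell(t))}\,dt.
\]
The integral of $J_B$ is the left side of \eqref{fisherB}. Lemma \ref{lem:area}, \eqref{layer} and H\"older's inequality now give
\[
\|Nf\|_p^p\lesssim\sum_B\|S_Bf\|_p^p\lesssim\big(\|Nf\|_p^p\big)^{1-\frac p2}\big((p-1)^{-k}\|f\|_p^p\big)^{\frac p2}.
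\]
Since $\|Nf\|_p$ is finite, it follows that
\begin{equation}\label{strongS}
\|Nf\|_p+\sum_B\|S_Bf\|_p\lesssim(p-1)^{-k}\|f\|_p,\quad1<p\le\tfrac32.
\end{equation}
This proves (I).

For (II), fix $\eta>0$ and define
\[
E(\lambda):=\int\Psi(f/\lambda)+\eta\int(f/\lambda)^{3/2},\qquad K:=\sup_{\lambda>0}\frac{|\{Nf>\lambda\}|}{E(\lambda)}.
\]
Since $N$ is bounded on $L^{3/2}$, the second term of $E$ makes $K$ finite. No constant below depends on $\eta$. Note that
\begin{equation}\label{scaling}
E(\lambda y)\le y^{-1}E(\lambda)\quad(y\ge1),\qquad E(\lambda y)\lesssim y^{-3/2}E(\lambda)\quad(0<y\le1).
\end{equation}
Let $\Lambda\ge1$. If $Nf(x)\le\Lambda\lambda$, then $S_Bf(x)$ involves only pairs $(y,t)$ with $u(y,\ell(t))\le\Lambda\lambda$. Thus Lemma \ref{lem:local}, applied to $f/(\Lambda\lambda)$, gives
\[
\int_{\{Nf\le\Lambda\lambda\}}(S_Bf)^2\lesssim(\Lambda\lambda)^2E(\Lambda\lambda).
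\]
By Chebyshev's inequality,
\[
|\{S_Bf>\lambda\}|\lesssim(K+\Lambda^2)E(\Lambda\lambda)\le(K/\Lambda+\Lambda)E(\lambda).
\]
The function $\Theta'(y)\max(y^{-1},y^{-3/2})$ is integrable on $(0,\infty)$, so \eqref{scaling} implies
\[
\int\Theta(S_Bf/\lambda)=\int_0^\infty\Theta'(y)\,|\{S_Bf>\lambda y\}|\,dy\lesssim(K/\Lambda+\Lambda)E(\lambda).
\]
By Lemma \ref{lem:area}, $K\le C(K/\Lambda+\Lambda)$, where $C\ge1$ depends only on $\ell$. The choice $\Lambda=2C$ gives $K\lesssim1$. Letting $\eta\to0$, we arrive at
\begin{equation}\label{weakS}
|\{Nf>\lambda\}|+\sum_B\int\Theta(S_Bf/\lambda)\lesssim\int\Psi(f/\lambda),
\end{equation}
which contains (II).
\end{proof}

The proof of Lemma \ref{lem:area} starts from the Lawrence--Varchenko decomposition of a polyhedron into signed cones \cite{La,Va}. Our polyhedra may be unbounded, so we include a proof of the form we use.

\begin{proof}[Proof of Lemma \ref{lem:area}]
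\emph{Step 1: the polyhedral identity.}
Choose $\theta\in(0,1)^n$ such that, for all $z\in\Z^n$ and $t\in\R^k$, the forms $\ell_a$ for which $\ell_a(t)=z_a+\theta_a$ are linearly independent. This excludes only countably many hyperplanes of values of $\theta$. Put
\[
P(z):=\{t:\ \ell(t)\le z+\theta\},\qquad z(t):=\big(\lceil\ell_a(t)-\theta_a\rceil\big)_{a\in[n]},
\]
so that $t\in P(z)$ if and only if $z\ge z(t)$. For $j\in\Z^B$, let $t_{B,j}$ be the solution of $\ell_a(t)=j_a+\theta_a$, $a\in B$.

Consider linear forms $\zeta=\sum_{a\in[n]}w_a\ell_a$ with all $w_a>0$. For each basis, write $\zeta=\sum_{a\in B}\zeta_{B,a}\ell_a$. Call $\zeta$ regular if no $\zeta_{B,a}$ vanishes; this holds for a dense set of $w$. Fix a regular $\zeta$, and let $\epsilon_{B,a}=1$ if $\zeta_{B,a}<0$ and $\epsilon_{B,a}=0$ otherwise. We claim that
\begin{equation}\label{LV}
1_{\{z\ge z(t)\}}=\sum_B1_{\{z\ge z(t_{B,z_B})\}}\prod_{a\in B}\big(1_{\{z_a\ge z_a(t)\}}-\epsilon_{B,a}\big).
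\end{equation}

Fix $z$ and $t$. If $P=P(z)$ is empty, both sides vanish. Otherwise, call $A\subseteq[n]$ a face if
\[
P_A:=\{t'\in P:\ \ell_a(t')=z_a+\theta_a\text{ for }a\in A\}
\]
is nonempty. A basis $B$ is a face exactly when $z\ge z(t_{B,z_B})$.

Since all $w_a$ are positive and $\ell$ is injective, the sets $P\cap\{\zeta\ge c\}$ are compact. So, for a face $A$, the maximum of $\zeta$ on $P_A$ is attained at a vertex. By the choice of $\theta$, the constraints active at a vertex of $P_A$ form a basis $B\supseteq A$. That vertex is a maximizer if and only if $\zeta_{B,a}>0$ for all $a\in B\setminus A$, and then it is the only maximizer. Hence the faces are partitioned into the families
\[
\{A:\ B^-\subseteq A\subseteq B\},\qquad B^-:=\{a\in B:\ \epsilon_{B,a}=1\},
\]
where $B$ runs over the bases that are faces. Let $y_a=1$ if $\ell_a(t)>z_a+\theta_a$, and $y_a=0$ otherwise. Then
\begin{equation}\label{faces}
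\sum_{A\text{ face}}\ \prod_{a\in A}(-y_a)=\sum_{B\text{ face}}\ \prod_{a\in B^-}(-y_a)\prod_{a\in B\setminus B^-}(1-y_a).
\end{equation}
The right side of \eqref{faces} is the right side of \eqref{LV}, and the left side does not depend on $\zeta$.

If $t\in P$, the left side of \eqref{faces} equals $1$. If $t\notin P$, some $y_a$ equals $1$, so we can evaluate \eqref{faces} with a regular form satisfying $\sum_aw_a(\ell_a(t)-z_a-\theta_a)>0$. For this form, $\zeta(t)>\max_P\zeta$. A nonzero term on the right requires $y_a=1$ on $B^-$ and $y_a=0$ on $B\setminus B^-$. It would give
\[
\zeta(t)-\zeta(t_{B,z_B})=\sum_{a\in B}\zeta_{B,a}\big(\ell_a(t)-z_a-\theta_a\big)\le0,
\]
which is impossible because $t_{B,z_B}\in P$. So the sum is $0$, and \eqref{LV} is proved.

\emph{Step 2: a representation of the averages.}
Let $L\ge2$ be a large constant depending only on $\ell$, and put $U(z)=u(\cdot,z+L\one)$. All coordinates of $z(t)+L\one-\ell(t)$ lie in $[L-1,L+1]$, so a comparison of the Gaussian kernels gives
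\begin{equation}\label{NU}
Nf\lesssim\sup_tU(z(t)).
\end{equation}
Let $\Delta_aU(z)=U(z)-U(z+\mathbf e_a)$, where $\mathbf e_a$ is the $a$th unit vector, and let $\Delta_A=\prod_{a\in A}\Delta_a$. The Fourier multipliers of the maps $f\mapsto\Delta_{[n]}U(z)$, $z\in\Z^n$, are nonnegative and add up to $1$ a.e. Hence $\sum_z\Delta_{[n]}U(z)$ converges unconditionally in $L^2$, and
\[
U(z(t))=\sum_{z\ge z(t)}\Delta_{[n]}U(z).
\]
We insert \eqref{LV}. For fixed $B$ and $z_B=j$, the sum over $z_{B^c}$ telescopes. Thus, in $L^2$,
\begin{equation}\label{rep}
U(z(t))=\sum_B\sum_{j\in\Z^B}g_{B,j}\prod_{a\in B}\big(1_{\{j_a\ge z_a(t)\}}-\epsilon_{B,a}\big),\qquad g_{B,j}:=\Delta_BU(z(t_{B,j})).
\end{equation}

\emph{Step 3: reduction to Lemma \ref{lem:split}.}
Fix $B$ and $j$. For $t\in Q_j$ we have $|t-t_{B,j}|\lesssim1$. So, if $L$ is large enough, the vector $d=z(t_{B,j})+L\one-\ell(t)$ belongs to $[1,2L]^n$. Define $\chi^t$ by
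\[
\hat\chi^t(\xi):=\frac{e^{|\xi|^2/2}}{|Q_j|}\prod_{a\in B}\frac{\hat\gamma(e^{d_a}\xi_a)-\hat\gamma(e^{d_a+1}\xi_a)}{(i\xi_a)^2}\prod_{a\notin B}\hat\gamma(e^{d_a}\xi_a).
\]
As $\hat\gamma(y)=e^{-y^2/2}$ and $1\le d_a\le 2L$, these functions form a bounded subset of $\mathcal S(\R^n)$. Taking Fourier transforms, we find that
\[
(\partial_B\chi^t)_{\ell(t)}*F_B(\cdot,t)=|Q_j|^{-1}g_{B,j},\quad t\in Q_j.
\]
Thus the $g_{B,j}$ have the form \eqref{defW}. Let $W_{B,J}$ be the operator of the test family obtained by keeping only the cells $Q_j$ with $|j|\le J$.

There are only countably many values of $z(t)$. So, along some sequence $J\to\infty$, the sums over $|j|\le J$ in \eqref{rep} converge a.e.\ for all $t$ at once. Expanding the product in \eqref{rep} gives, along this sequence,
\[
\sup_tU(z(t))\le2^k\liminf_{J}\sum_BW_{B,J}F_B\quad\text{a.e.}
\]
The lemma follows from \eqref{NU}, Fatou's lemma and Lemma \ref{lem:split}.
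\end{proof}

It remains to prove our substitute for Brossard's inequality. This is the only place where \eqref{hyp} is used. The ordering by slopes in the case $k=2$ is modeled on the monotonicity used to count breakpoints in parametric matroid optimization; see \cite{Ep} for that problem.

\begin{proof}[Proof of Lemma \ref{lem:local}]
Write $\mathcal E=\int\Psi(f)$, and let $c\in\{1,2\}$. For $A\subseteq[n]$ and $b\notin A$, put
\begin{gather*}
I_A(s):=\int\frac{u_A^2}{c+u}\,dx,\qquad q_{A,b}(s):=2\int\Big(u_{A\cup\{b\}}-\frac{u_Au_{\{b\}}}{c+u}\Big)^2\frac{dx}{c+u},\\
V_{A,b}:=\int_{\R^k}q_{A,b}(\ell(t))\,dt\in[0,\infty].
\end{gather*}
By \eqref{hessian} and \eqref{ito} with $\delta=1$, we have $\partial_{s_b}I_A=-q_{A,b}$.

Suppose that $A$ indexes $k-1$ linearly independent forms, and let $v\ne0$ be a vector annihilated by them. The lines parallel to $v$ are parametrized by $s_A=(\ell_a(t))_{a\in A}$, and on each of them
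\[
\frac d{d\tau}I_A(\ell(t+\tau v))=-\sum_{b\notin A}\ell_b(v)\,q_{A,b}(\ell(t+\tau v)).
\]
We integrate over a finite segment, move the terms with $\ell_b(v)<0$ to the other side, and use $0\le I_A\le\sup_{s_{A^c}}I_A$ at the endpoints. We then let the segment fill the line and integrate in $s_A$. By \eqref{fisher1}, this gives
\begin{equation}\label{balance}
\sum_{b:\ \ell_b(v)>0}V_{A,b}\lesssim\mathcal E+\sum_{b:\ \ell_b(v)<0}V_{A,b}.
\end{equation}

We claim that every basis $B$ has an element $b$, independent of $c$, such that
\begin{equation}\label{claim}
V_{A,b}\lesssim\mathcal E,\qquad A=B\setminus\{b\}.
\end{equation}
By \eqref{balance}, this holds if $v$ can be chosen with $\ell_b(v)>0$ and $\ell(v)\ge0$. Such a choice exists when $k=1$, by taking $v=t^*$, and also when $n=k$.

Let $n=k+1$. Up to a factor, there is exactly one relation $\sum_a\alpha_a\ell_a=0$. Evaluating it at $t^*$ shows that it has coefficients of both signs. If $B=[n]\setminus\{a_0\}$, then $\alpha_{a_0}\neq0$. Choose $b$ with $\alpha_b\alpha_{a_0}<0$, and normalize $v$ by $\ell_b(v)=1$. Then $\ell_{a_0}(v)=-\alpha_b/\alpha_{a_0}>0$, and \eqref{claim} follows.

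Finally, let $k=2$ and let $n$ be arbitrary. Now the forms may take both signs on $v$, but we have the symmetry
\[
V_{\{a\},b}=V_{\{b\},a},
\]
which is visible in the definition of $q$. Choose $t'$ linearly independent of $t^*$, and put $\kappa_a=\ell_a(t')/\ell_a(t^*)$. For $A=\{a\}$ we take $v=t'-\kappa_at^*$, so that $\ell_b(v)=\ell_b(t^*)(\kappa_b-\kappa_a)$. Then \eqref{balance} becomes
\[
\sum_{b:\ \kappa_b>\kappa_a}V_{\{a\},b}\lesssim\mathcal E+\sum_{b:\ \kappa_b<\kappa_a}V_{\{b\},a}.
\]
Each term of the last sum occurs on the left side for an index of smaller slope. Induction in increasing order of $\kappa_a$ therefore shows that $V_{\{a\},b}\lesssim\mathcal E$ whenever $\kappa_a<\kappa_b$. The two elements of a basis have different slopes, so \eqref{claim} is proved.

To finish, take $A$ and $b$ as in \eqref{claim}, and let $X_c=u_B-u_Au_{\{b\}}/(c+u)$. Then
\[
u_B=(2+u)X_2-(1+u)X_1.
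\]
Where $u\le1$, it follows that
\[
u_B^2\lesssim\frac{X_1^2}{1+u}+\frac{X_2^2}{2+u}.
\]
We integrate at $s=\ell(t)$ and apply \eqref{claim} with $c=1$ and $c=2$.
\end{proof}

\begin{remark}\label{rem:sharp}
Both exponents in Theorem \ref{thm:max} are optimal for every $\ell$. Fix a basis $B$, take the indicator of $[0,1]^B\times[-r,r]^{B^c}$, and let $r\to\infty$. After normalization, an estimate for $M_\ell$ passes to the centered strong maximal function of the unit cube in $\R^k$, which is comparable to $\prod_{a\in B}(1+|x_a|)^{-1}$. This function has $L^p$ norm comparable to $(p-1)^{-k}$ near $p=1$. For small $\lambda$, it exceeds $\lambda$ on a set of measure comparable to $\lambda^{-1}\log^{k-1}(1/\lambda)$.

The expanding assumption cannot be dropped from (II). For $\ell(t)=(t_1,t_2,-t_1-t_2)$, all the rectangles have the same volume. If $f=1_{[0,\varepsilon]^3}$, then $M_\ell f\gtrsim\varepsilon^3$ on the set $\{x:\ x_a\ge\varepsilon\text{ for all }a,\ x_1x_2x_3\le1\}$. This set has measure comparable to $\log^2(1/\varepsilon)$, while (II) would allow only $\log(1/\varepsilon)$.
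\end{remark}

For $k\ge3$, the quantity $q_{B\setminus\{b\},b}$ depends on the choice of $b\in B$, and the induction on slopes is no longer available. This leaves the following open.

\medskip
\noindent\textbf{Question.} Does (II) hold for every expanding $\ell$ when $3\le k\le n-2$?

\section{Singular Integrals of Dilation Groups}

We now turn to the operators of Ricci and Stein \cite{RS}, with smooth building blocks. A function $\varphi\in\mathcal S(\R^n)$ is called \emph{cancellative} if
\[
\int\varphi\,dx_{A^c}\equiv0\quad\text{for every }A\subseteq[n]\text{ that is not spanning}.
\]
For the Zygmund dilations, this says that the integral of $\varphi$ in any two of the three variables vanishes. Given a test family $\varphi^t$ of cancellative functions, let
\begin{equation}\label{defT}
Tf:=\int_{\R^k}(\varphi^t)_{\ell(t)}*f\,dt.
\end{equation}
Kernels of the usual form $\sum_{j\in\Z^k}(\varphi^j)_{\ell(j)}$ are included, by taking $\varphi^t=(\varphi^j)_{\ell(j-t)}$ for $t\in j+[0,1)^k$. The restriction to a bounded set of $t$ is only a truncation, and it is removed in Remark \ref{rem:last}.

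\begin{theorem}\label{thm:sing}
For every injective linear map $\ell:\R^k\to\R^n$ and every $T$ as in \eqref{defT},
\begin{equation}
\|Tf\|_p\lesssim(pp')^k\|f\|_p,\quad1<p<\infty.\tag{i}
\end{equation}
If \eqref{hyp} holds, and in particular for the Zygmund dilations, then also
\begin{equation}
|\{|Tf|>\lambda\}|\lesssim\int\frac{|f|}\lambda\log^{k-1}\Big(e+\frac{|f|}\lambda\Big),\quad\lambda>0.\tag{ii}
\end{equation}
The constants depend only on $\ell$ and on the Schwartz bounds of the $\varphi^t$.
\end{theorem}

\begin{proof}
By linearity and approximation, we may assume that $f$ is admissible. For a basis $B$, a test family $\chi^t$ and $\sigma\in\R^n$, consider
\[
T'f:=\int_{\R^k}(\partial_B\chi^t)_{\ell(t)+\sigma}*u_B(\cdot,\ell(t)+\sigma)\,dt.
\]
If $\sigma=0$, then $|T'f|\le WF_B$. Lemma \ref{lem:split}, together with \eqref{layer} and \eqref{strongS}, gives
\begin{equation}\label{elem1}
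\|T'f\|_p\lesssim(p-1)^{-k}\|f\|_p,\quad1<p\le\tfrac32.
\end{equation}
Under \eqref{hyp}, the same lemma and \eqref{weakS} give
\begin{equation}\label{elem2}
|\{|T'f|>\lambda\}|\lesssim\int\Psi(f/\lambda).
\end{equation}
The extension of $x\mapsto f(e^\sigma x)$ is $u(e^\sigma x,s+\sigma)$. By this change of variables, \eqref{elem1} and \eqref{elem2} hold for every $\sigma$ with the same constants.

Applying Lemma \ref{lem:decomp} below to each $\varphi^t$, we obtain
\[
Tf=\sum_{B,m,\nu}e^{-|m|-\nu}\,T'_{B,m,\nu}f
\]
in $L^2$. Here $T'_{B,m,\nu}$ is an operator of the above form with $\sigma=m-\nu\one$, and the test families are bounded uniformly in $B,m,\nu$. Summing \eqref{elem1} proves (i) for $p\le\frac32$. The adjoint of $T$ again has the form \eqref{defT}, which gives (i) for $p\ge3$. Interpolation covers the remaining range.

For (ii), put $\lambda_{m,\nu}=c\lambda e^{(|m|+\nu)/2}$, where $c>0$ is chosen so that $\sum_{B,m,\nu}e^{-|m|-\nu}\lambda_{m,\nu}=\lambda$. By \eqref{elem2},
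\[
|\{|Tf|>\lambda\}|\lesssim\sum_{B,m,\nu}\int\Psi(f/\lambda_{m,\nu})\lesssim\sum_{B,m,\nu}e^{-(|m|+\nu)/2}\int\Psi(f/\lambda),
\]
and the last series converges.
\end{proof}

In the next lemma, $\nu$ runs over the nonnegative integers, $m$ runs over the vectors of nonnegative integers that vanish outside $B$, and $|m|=\sum_am_a$.

\begin{lemma}\label{lem:decomp}
For every cancellative $\varphi$ there are Schwartz functions $\chi^{B,m,\nu}$ such that, for a.e.\ $\xi$,
\[
\hat\varphi(\xi)=\sum_{B,m,\nu}e^{-|m|-\nu}\Big[\hat\chi^{B,m,\nu}(\eta)\,e^{-|\eta|^2/2}\prod_{a\in B}(i\eta_a)^2\Big]_{\eta=e^{m-\nu\one}\xi}.
\]
The maps $\varphi\mapsto\chi^{B,m,\nu}$ are linear and equicontinuous in the Schwartz topology.
\end{lemma}

\begin{proof}
Let $E_a\varphi=\gamma(x_a)\int\varphi\,dx_a$. These operators commute, and $(1-E_a)\varphi$ is the $x_a$-derivative of a Schwartz function that depends linearly and continuously on $\varphi$. In the expansion
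\[
\varphi=\sum_{A\subseteq[n]}\prod_{a\in A}(1-E_a)\prod_{a\notin A}E_a\varphi,
\]
the terms with $A$ not spanning vanish. Every other $A$ contains a basis, and so
\begin{equation}\label{derivs}
\varphi=\sum_B\partial_B\psi^B,\qquad\psi^B\in\mathcal S(\R^n).
\end{equation}

Fix $B$. Let $\beta_0$ be a smooth function on the line, equal to $0$ for $|y|\le\frac12$ and to $1$ for $|y|\ge1$. For all $j\ge1$, let $\beta_j(y)=\beta_0(y)-\beta_0(y/e)$. Then $\sum_{j\ge0}\beta_j(e^jy)=1$ for $y\ne0$. Hence, a.e.,
\[
\widehat{\partial_B\psi^B}(\xi)=\sum_me^{-|m|}\omega^m(e^m\xi),\qquad\omega^m(\xi):=\hat\psi^B(e^{-m}\xi)\prod_{a\in B}i\xi_a\beta_{m_a}(\xi_a).
\]
On the support of $\omega^m$ we have $|\xi_a|\le e$ whenever $m_a\ge1$, so the $\omega^m$ form a bounded subset of $\mathcal S(\R^n)$. On the same support, $|\xi_a|\ge\frac12$ for all $a\in B$.

Next, let $\alpha_0$ be smooth on $\R^n$, equal to $1$ for $|\eta|\le1$ and to $0$ for $|\eta|\ge2$. For all $\nu\ge1$, let $\alpha_\nu(\eta)=\alpha_0(\eta)-\alpha_0(e\eta)$. Then $\sum_\nu\alpha_\nu(e^{-\nu}\xi)=1$, and the required identity holds with
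\[
\hat\chi^{B,m,\nu}(\eta):=e^\nu\alpha_\nu(\eta)\,e^{|\eta|^2/2}\,\omega^m(e^\nu\eta)\prod_{a\in B}(i\eta_a)^{-2}.
\]
On the support of this function, $|\eta|\le2$ and $|\eta_a|\ge\frac12e^{-\nu}$ for $a\in B$. So each of its derivatives is bounded by a fixed power of $e^\nu$ times derivatives of $\omega^m$ at $e^\nu\eta$. For $\nu\ge1$ we have $|e^\nu\eta|\ge e^{\nu-1}$ on the support, and the rapid decay of $\omega^m$ absorbs this power. This gives the uniform Schwartz bounds.
\end{proof}

\begin{remark}\label{rem:last}
By \eqref{derivs}, we have $\int_{\R^k}|\hat\varphi^t(e^{\ell(t)}\xi)|\,dt\lesssim1$ even if $\varphi^t$ is not truncated in $t$. So the truncated operators converge strongly on $L^2$, and Theorem \ref{thm:sing} passes to the limit by Fatou's lemma.

The theorem is sharp for every $\ell$. Fix a basis $B$ and take the cancellative function $\varphi^t(x)=\prod_{a\in B}x_a\gamma(x_a)\prod_{a\notin B}\gamma(x_a)$. The limiting argument of Remark \ref{rem:sharp} transfers uniform bounds for the truncations of $T$ to a nonzero multiple of the $k$-fold Hilbert transform on $\R^k$. That operator maps the indicator of the unit cube to a function comparable to $\prod_ax_a^{-1}$ on $[2,\infty)^k$. Hence neither the exponent $k$ in (i) nor the exponent $k-1$ in (ii) can be lowered.
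\end{remark}

\begin{thebibliography}{99}

\bibitem{BP} O. Bakas and I. Parissis, \emph{Endpoint estimates for multiparameter multipliers of Marcinkiewicz type}, arXiv:2607.21153.

\bibitem{Br} J. Brossard, \emph{Comparaison des ``normes'' $L^p$ du processus croissant et de la variable maximale pour les martingales r\'eguli\`eres \`a deux indices. Th\'eor\`eme local correspondant}, Ann. Probab. 8 (1980).

\bibitem{CF} S.-Y. A. Chang and R. Fefferman, \emph{A continuous version of duality of $H^1$ with BMO on the bidisc}, Ann. of Math. 112 (1980).

\bibitem{Ch} J. Chen, \emph{Fefferman--Stein type distribution function inequalities on product spaces}, arXiv:2611.11186.

\bibitem{Co} A. C\'ordoba, \emph{Maximal functions, covering lemmas and Fourier multipliers}, Proc. Sympos. Pure Math. 35, Part 1, Amer. Math. Soc., 1979.

\bibitem{Ep} D. Eppstein, \emph{Geometric lower bounds for parametric matroid optimization}, Discrete Comput. Geom. 20 (1998).

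\bibitem{Fe} R. Fefferman, \emph{A note on a lemma of Z\'o}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem{FP} R. Fefferman and J. Pipher, \emph{Multiparameter operators and sharp weighted inequalities}, Amer. J. Math. 119 (1997).

\bibitem{HLMV} T. Hyt\"onen, K. Li, H. Martikainen and E. Vuorinen, \emph{Multiresolution analysis and Zygmund dilations}, arXiv preprint, 2022.

\bibitem{La} J. Lawrence, \emph{Polytope volume computation}, Math. Comp. 57 (1991).

\bibitem{Ma} H. Martikainen, \emph{The Zygmund conjecture and the geometry of multiparameter maximal operators}, arXiv:2609.23895.

\bibitem{Me} K. Merryfield, \emph{On the area integral, Carleson measures and $H^p$ in the polydisc}, Indiana Univ. Math. J. 34 (1985).

\bibitem{NT} F. Nazarov and S. Treil, \emph{The hunt for a Bellman function}, St. Petersburg Math. J. 8 (1997).

\bibitem{Re} G. Rey, \emph{Another counterexample to Zygmund's conjecture}, Proc. Amer. Math. Soc. 148 (2020).

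\bibitem{RS} F. Ricci and E. M. Stein, \emph{Multiparameter singular integrals and maximal functions}, Ann. Inst. Fourier 42 (1992).

\bibitem{Sh} S. Shaabani, \emph{The operator norm of paraproducts on bi-parameter Hardy spaces}, arXiv preprint, 2024.

\bibitem{So} F. Soria, \emph{Examples and counterexamples to a conjecture in the theory of differentiation of integrals}, Ann. of Math. 123 (1986).

\bibitem{Va} A. N. Varchenko, \emph{Combinatorics and topology of the arrangement of affine hyperplanes in the real space}, Funct. Anal. Appl. 21 (1987).

\bibitem{Ya} S. Yano, \emph{Notes on Fourier analysis (XXIX): An extrapolation theorem}, J. Math. Soc. Japan 3 (1951).

\end{thebibliography}

\end{document}
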